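\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{maintheorem}{Theorem \ref{thm:main}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\lin}{span}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\st}{st}

\begin{document}

\title{Counting $k$-Sets in Four and More Dimensions\footnote{{\bf MSC classes:} 52C10, 52C35, 52C45.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
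  We prove that $n$ points in general position in $\R^4$ span $O(n^{4-1/6})$ halving hyperplanes, which improves Sharir's bound of $O(n^{4-1/18})$.
  More generally, the number of $k$-facets in $\R^d$ is $O(n^{d-1/c_d})$, with $c_d = (d-1)(d-2)\cdots\lceil d/2\rceil$.
  This improves Rubin's bound for $5 \leq d \leq 11$.
  The proof studies the $k$-facets one vertex star at a time.
\end{abstract}

\section{Introduction}
\label{sec:1}

A \emph{$k$-set} of $n$ points in $\R^d$ is a subset of $k$ points that can be cut off by a hyperplane.
The question of how many $k$-sets there can be was raised in the early 1970s by Lov\'asz \cite{Lov71} and by Erd\H{o}s, Lov\'asz, Simmons, and Straus \cite{ELSS73}, and it is open in every dimension $d \geq 2$.
It governs the size of levels in hyperplane arrangements and of higher-order power diagrams.
One usually counts the closely related \emph{$k$-facets}, which are the sets of $d$ points whose hyperplane has exactly $k$ points on one side.
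The central case is $k = (n-d)/2$, in which the hyperplanes are called \emph{halving}.
We refer to \cite[Chap.~11]{Mat02} for an introduction.

\medskip
T\'oth \cite{Tot01} constructed sets with $n^{d-1} e^{\Omega(\sqrt{\log n})}$ halving hyperplanes, and the upper bounds are far from this number.
In the plane, Dey \cite{Dey98} proved $O(n^{4/3})$.
In $\R^3$, the first subcubic bound is due to B\'ar\'any, F\"uredi, and Lov\'asz \cite{BFL90}.
It was lowered to $O(n^{8/3})$ by Dey and Edelsbrunner \cite{DeEd94} and to $O(n^{5/2})$ by Sharir, Smorodinsky, and Tardos \cite{SST01}.

\medskip
The savings over the trivial bound, $O(n^d)$, are much smaller from four dimensions on.
In $\R^4$, Matou\v{s}ek, Sharir, Smorodinsky, and Wagner \cite{MSSW06} obtained $O(n^{4-2/45})$, which Sharir \cite{Sha11} improved to $O(n^{4-1/18})$.
In higher dimensions, the bounds come from point selection theorems \cite{ABFK92,ZiVr92}.
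Along this line, Rubin \cite{Rub24} proved $O(n^{d-1/r_d+\eta})$ for every $\eta>0$, in which $r_d = d(d-1)^4+d(d-1)$.
Our main result extends the three-dimensional bound of \cite{SST01} to all dimensions.

\begin{maintheorem}
  Let $d \geq 3$ and $c_d = (d-1)(d-2)\cdots\lceil d/2\rceil$.
  For every $k$, a set of $n$ points in general position in $\R^d$ has $O(n^{d-1/c_d})$ $k$-facets.
\end{maintheorem}

All implied constants in this paper depend only on $d$.
Table~\ref{tab:bounds} compares the theorem with the best earlier bounds known to us.
It is stronger for $4 \leq d \leq 11$, while Rubin's bound is stronger for $d \geq 12$.
The theorem does not close the gap to the lower bound in any dimension.

\begin{table}[hbt]
  \centering\small
  \begin{tabular}{l|rrrrrrrrr}
    $d$ & 3 & 4 & 5 & 6 & 7 & 8 & 9 & 10 & 11 \\ \hline
    \cite{SST01,Sha11,Rub24} & 2 & 18 & 1300 & 3780 & 9114 & 19264 & 36936 & 65700 & 110110 \\
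    Theorem~\ref{thm:main} & 2 & 6 & 12 & 60 & 120 & 840 & 1680 & 15120 & 30240
  \end{tabular}
  \caption{The constant $c$ in bounds of the form $O(n^{d-1/c})$, ignoring the $\eta$ in Rubin's bound.}
  \label{tab:bounds}
\end{table}

Our approach resembles the analysis of level-$2$ hypertriangulations by Edelsbrunner, Garber, Ghafari, Heiss, and Saghafian \cite{EGGHS22}.
They invert the aging function, which turns cells of a higher level into triangles spanned by the given points, and they control these triangles with two arguments.
The first views the cells that share a label from the point with this label, and considers the closest crossing along a segment \cite[Lem.~4.2]{EGGHS22}.
The second is a walk that enters a triangle whenever it leaves one \cite[Lem.~4.3]{EGGHS22}.
We use two similar arguments, which are quantitative and valid at every level and in every dimension.

\medskip
Both have ancestors in the literature on $k$-sets.
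The balance property in Lemma~\ref{lem:balance} and the walk that proves Corollary~\ref{cor:lovasz} are due to Lov\'asz \cite{Lov71}; see also \cite{BFL90}.
The case $m=3$ of Lemma~\ref{lem:step} is the argument of \cite{SST01}, and Lemma~\ref{lem:stars} is related to Dey's bound on the number of crossings \cite{Dey98} and to its use for planar sections in \cite{MSSW06}.
The new ingredient is to walk in a Cartesian power of the space.
This lets us count common points of several simplices at once, from below as well as from above.

\medskip
Section~\ref{sec:2} passes from the cells of a level to balanced families of simplices.
Section~\ref{sec:3} introduces probes and describes what happens when a probe moves.
Section~\ref{sec:4} proves the main result and derives bounds for $k$-sets and coherent hypertriangulations.
Section~\ref{sec:5} lists questions that remain open.

\section{Introduction to Balanced Families}
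\label{sec:2}

This section explains how $k$-sets, hypertriangulations, and $k$-facets are related, and it isolates the one property of $k$-facets we need.

\subsection{Levels and Aging}
\label{sec:2.1}

Let $A$ be a set of $n>d$ points in $\R^d$ in \emph{general position}, meaning that no $d+1$ of them lie on a hyperplane.
Write $a_I$ for the sum of the points in $I \subseteq A$, and $A^{(k)}$ for the set of sums with $|I|=k$.
The vertices of the polytope $\conv A^{(k)}$ correspond to the $k$-sets of $A$.
To describe its facets, take $d$ points, $\Delta \subseteq A$, and let $I$ be the set of points on one side of their hyperplane.
If $g = k-|I|$ satisfies $1 \leq g \leq d-1$, then
\begin{equation}
  \conv \{ a_{I \cup G} \mid G \subseteq \Delta,\ |G| = g \}
  \label{eq:cell}
\end{equation}
is a facet of $\conv A^{(k)}$, and all facets are of this form; see \cite{AnWe03}.
The lower facets project to a \emph{coherent level-$k$ hypertriangulation} in $\R^{d-1}$; see \cite{EGGHS22,OlSa22}.

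\medskip
For $d=3$, the cell \eqref{eq:cell} is called a white triangle if $g=1$ and a black triangle if $g=2$.
The \emph{aging function} keeps $\Delta$ and $I$ and increases $g$.
By inverting it and then dropping the common label, $I$, we turn the cell into the simplex spanned by $\Delta$, which is an $|I|$-facet of $A$.
Unlike the cells, these simplices overlap, and we will count them by measuring the overlap.

\subsection{Balanced Families}
\label{sec:2.2}

It is convenient to work with vectors.
Let $m \geq 2$, let $U$ be a real vector space of dimension $m+1$, and let $V$ be a set of at most $n$ vectors in $U$.
A \emph{simplex} is a subset of $m$ vectors of $V$, and a \emph{ridge} is a subset of $m-1$ vectors.
We write $\cone X$ for the set of linear combinations of $X$ in which all coefficients are strictly positive.
We call $V$ \emph{generic} if
\begin{itemize}
  \item[(G1)] any $m+1$ or fewer vectors of $V$ are linearly independent;
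  \item[(G2)] the spans of any $m$ pairwise disjoint simplices meet in a line, and this line does not lie in the span of a ridge of one of these simplices;
  \item[(G3)] if $m \geq 3$, $p \in V$, and $R_1, \ldots, R_{m-1}$ are pairwise disjoint ridges that avoid $p$, then the spans of $R_1, R_2, R_3 \cup \{p\}, \ldots, R_{m-1} \cup \{p\}$ meet only in the origin.
\end{itemize}

\begin{definition}
  \label{def:balanced}
  Let $\F$ be a family of simplices.
  An \emph{apex} of a ridge, $R$, is a vector $v$ with $R \cup \{v\} \in \F$.
  The family is \emph{balanced} if
  $$
    \Big| \sum\nolimits_{v \text{ apex of } R} \sgn \xi(v) \Big| \leq 2
  $$
  for every ridge, $R$, and every linear function, $\xi \colon U \to \R$, that vanishes on $R$ but on none of its apexes.
\end{definition}

For a point set $A \subseteq \R^d$, we set $m=d$ and $V = \{(1,a) \mid a \in A\}$.

\begin{lemma}
  \label{lem:balance}
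  For every $k$, the $k$-facets of $A$ form a balanced family.
\end{lemma}
\begin{proof}
  Fix $R$ and $\xi \neq 0$, and project the vectors of $V \setminus R$ to the plane $U/\lin R$.
  After a small perturbation of $\xi$ in this plane, it vanishes on none of them.
  Choose coordinates so that $\xi>0$ is the upper half-plane.
  Rotate a directed line about the origin, letting its angle increase from $0$ to $2\pi$, and count the vectors to its left.
  The count drops by one when the front half of the line passes a vector, and it rises by one when the back half does.
  A step between $k$ and $k+1$, in either direction, corresponds to an apex of $R$ together with a side of its hyperplane that contains exactly $k$ points.

  These steps alternate between down and up.
  For angles between $0$ and $\pi$, the down-steps have $\xi(v)>0$ and the up-steps have $\xi(v)<0$, so their signs add up to $-1$, $0$, or $1$.
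  For angles between $\pi$ and $2\pi$, the same holds with the signs exchanged.
  Every apex accounts for one step, unless $2k=n-d$, in which case every apex accounts for two.
  The claim follows in both cases.
\end{proof}

\subsection{Stars and Links}
\label{sec:2.3}

The \emph{star} of $p \in V$ is the family $\st(p) = \{\Delta \in \F \mid p \in \Delta\}$.
For $m \geq 3$, the \emph{link} of $p$ is the family $\F/p = \{\Delta \setminus \{p\} \mid \Delta \in \st(p)\}$, regarded as a family of simplices of $V/p$, which is the image of $V \setminus \{p\}$ in $U/\lin\{p\}$.
Thus the link is the star as seen from $p$, and passing to it decreases $m$ by one.

\medskip
If $\F$ is balanced, then so are its stars and links.
Indeed, a ridge that contains $p$ has the same apexes in $\st(p)$ as in $\F$, and any other ridge has at most one apex in $\st(p)$.
The conditions for $\F/p$ are the conditions for $\F$ at the ridges that contain $p$.

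\begin{remark}
  A small perturbation of $A$ does not change its $k$-facets, so we may assume that the coordinates of the points are algebraically independent.
  Then $V$ and all its iterated quotients are generic.
  To see this, note that each of (G1), (G2), (G3) asks that certain polynomials in the coordinates do not vanish.
  These polynomials are not identically zero, because the spans of disjoint sets can be chosen independently of each other.
  In (G3), for example, the first two spans can be chosen to meet in a subspace of dimension $m-3$ that avoids $p$, and $m-3$ general hyperplanes through $p$ cut this subspace down to the origin.
  From now on, $V$ is generic.
\end{remark}

\section{Probes}
\label{sec:3}

The classic way to test a family of simplices is to pierce it with a line.
This section introduces a test for tuples of simplices.

\subsection{Piercing Tuples of Simplices}
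\label{sec:3.1}

Let $T = (\Delta_1, \ldots, \Delta_j)$ be a tuple of simplices, possibly with repetitions, and write
$$
  \lin T = \lin \Delta_1 \times \cdots \times \lin \Delta_j,
  \qquad
  \cone T = \cone \Delta_1 \times \cdots \times \cone \Delta_j .
$$
The space $\lin T$ has codimension $j$ in $U^j$.
Its vectors have $jm$ \emph{coordinates}, one for each vector of each simplex, and $\cone T$ is the set on which all coordinates are positive.

\begin{definition}
  \label{def:probe}
  A \emph{$j$-probe} is a linear subspace $E \subseteq U^j$ of dimension $j+1$.
  It \emph{pierces} $T$ if $E \cap \lin T$ is a line and this line meets $\cone T$.
  We write $N(E,\F)$ for the number of tuples in $\F^j$ pierced by $E$.
  The \emph{degree} of $\F$, denoted $\delta(\F)$, is the maximum of $N(L,\F)$ over all $1$-probes $L$.
\end{definition}

For a point set, the degree is the largest number of simplices crossed transversally by a line.
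We call $E$ \emph{regular for $T$} if $E \cap \lin T$ is a line on which no coordinate vanishes identically, and \emph{regular} if this holds for all $j$-tuples of simplices of $V$.
If $E$ is regular for $T$, then a small perturbation of $E$ does not affect whether it pierces $T$.
The regular probes are dense, so every probe can be made regular without losing any of the tuples it pierces.

\begin{example}
  \label{ex:product}
  Let $L$ be a regular $1$-probe, and choose a basis $u,z$ of $L$ such that $u$ lies in the span of no simplex.
  The \emph{product probe} is
  $$
    L_j = \{ (x_0 z + x_1 u, \ldots, x_0 z + x_j u) \mid x_0, x_1, \ldots, x_j \in \R \} .
  $$
  For each simplex, $\Delta$, there is a unique vector of the form $z_\Delta = z + tu$ in $\lin \Delta$, and none of its coordinates is zero.
  The intersection of $L_j$ with $\lin T$ is spanned by $(z_{\Delta_1}, \ldots, z_{\Delta_j})$, so $L_j$ is regular.
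  Let $\alpha$ and $\beta$ be the numbers of $\Delta \in \F$ with $z_\Delta \in \cone \Delta$ and with $-z_\Delta \in \cone \Delta$.
  Then $N(L,\F) = \alpha+\beta$ and $N(L_j,\F) = \alpha^j+\beta^j$.
  Hence,
  \begin{equation}
    2^{1-j} N(L,\F)^j \leq N(L_j,\F) \leq N(L,\F)^j
    \label{eq:product}
  \end{equation}
  for every family $\F$.
\end{example}

\subsection{Moving a Probe}
\label{sec:3.2}

When a probe moves across a ridge of a balanced family, it enters about as many tuples as it leaves.
The next lemma bounds the accumulated error in terms of shorter tuples.
It will be important that the list in the lemma does not depend on the family.

\begin{lemma}
  \label{lem:move}
  Let $E$ and $E'$ be regular $j$-probes.
  There is a list, $\mathcal H$, of at most $j(j+1) n^{m-1}$ $(j-1)$-probes such that every balanced family $\G$ of simplices of $V$ satisfies
  $$
    | N(E',\G) - N(E,\G) | \leq 2 \sum\nolimits_{H \in \mathcal H} N(H,\G) .
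  $$
  For $j=1$, each term $N(H,\G)$ is to be read as $1$.
\end{lemma}
\begin{proof}
  Choose bases of $E$ and $E'$ and perturb their $2j+2$ vectors generically.
  By regularity, this does not change the pierced tuples.
  Exchanging one basis vector at a time, we get from $E$ to $E'$ in $j+1$ steps, and it suffices to construct $j n^{m-1}$ probes for each step.
  We may therefore assume that $E$ and $E'$ are the kernels of two linear functions, $\psi$ and $\psi'$, on a subspace $W \subseteq U^j$ of dimension $j+2$.
  We may also assume that $W$, $E$, $E'$, and $E \cap E'$ meet every subspace $U_1 \times \cdots \times U_j$ in the smallest possible dimension, whenever each $U_i$ is $U$ or the span of a subset of $V$.
  All dimensions stated below follow from this assumption.

  \medskip
  First consider a single tuple, $T$.
  Then $S = W \cap \lin T$ is a plane, and $\psi, \psi'$ are linearly independent on $S$.
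  The set $K = W \cap \cone T$ is either empty or an open sector in $S$ with angle less than $\pi$.
  Call a ray in $S$ a \emph{corner} of $T$ if one coordinate vanishes on it and all others are positive.
  No two coordinates vanish at the same non-zero vector of $S$, so the corners are precisely the rays that bound $K$.
  By regularity, no corner lies in $E$ or $E'$.

  Turn a line in $S$ from $E \cap S$ to $E' \cap S$, through the two quadrants in which $\psi\psi'<0$.
  The line starts or stops meeting $K$ when it passes a corner.
  If the corner is spanned by $w$, then the line enters $K$ if the linear function
  $$
    \omega_w(x) = \psi(w)\psi'(x) - \psi'(w)\psi(x)
  $$
  is positive on $K$, and it leaves $K$ if this function is negative on $K$.
  Adding over all tuples, we get
  \begin{equation}
    N(E',\G) - N(E,\G) = \sum_{T \in \G^j} \; \sum_{w} \; \sgn \omega_w(K),
    \label{eq:corners}
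  \end{equation}
  in which the inner sum is over the corners of $T$ with $\psi(w)\psi'(w)<0$.

  \medskip
  Next we group the terms in \eqref{eq:corners}.
  Suppose the coordinate that vanishes on the corner belongs to the vector $v$ of $\Delta_i$.
  We record the index $i$, the ridge $R = \Delta_i \setminus \{v\}$, and the tuple $T' \in \G^{j-1}$ of the other simplices, but not $v$.
  Fix a triple $(i,R,T')$ that occurs, and let
  $$
    S' = \{ x \in W \mid x_\ell \in \lin \Delta_\ell \text{ for all } \ell \neq i \},
  $$
  which has dimension $3$.
  The map $\varphi \colon S' \to U/\lin R$ that sends $x$ to the class of $x_i$ has a one-dimensional kernel and is therefore onto.
  This kernel contains $w$, so the corner is determined by the triple.
  Conversely, $w$ spans a corner of the tuple obtained by inserting $R \cup \{v\}$ into $T'$ at position $i$, for \emph{every} apex $v$ of $R$ in $\G$.

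  Since $\omega_w(w)=0$, there is a linear function $\xi$ on $U/\lin R$ such that $\omega_w = \xi \circ \varphi$ on $S'$.
  For the tuple with apex $v$, the map $\varphi$ sends every vector of $K$ to a positive multiple of the class of $v$.
  Hence $\sgn \omega_w(K) = \sgn \xi(v)$, which in particular is not zero.
  Because $\G$ is balanced, the terms that belong to $(i,R,T')$ add up to at most $2$ in absolute value.

  \medskip
  It remains to count the triples.
  For $j=1$, there is at most one per ridge.
  For $j \geq 2$, the space $\{x \in W \mid x_i \in \lin R\}$ has dimension $j$, and deleting the $i$-th component maps it injectively into $U^{j-1}$.
  The image is a $(j-1)$-probe, $H_{i,R}$, which does not depend on $\G$.
  If $(i,R,T')$ occurs, then $H_{i,R} \cap \lin T'$ is spanned by the image of $w$, so $H_{i,R}$ pierces $T'$.
  The at most $j n^{m-1}$ probes $H_{i,R}$ thus form the required list for this step.
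\end{proof}

The case $j=1$ is the lemma of Lov\'asz.

\begin{corollary}
  \label{cor:lovasz}
  If $\F$ is a balanced family on $n$ points in $\R^d$, then $\delta(\F) \leq 4n^{d-1}$.
\end{corollary}
\begin{proof}
  The closed cones of the simplices meet the hyperplane $\{0\} \times \R^d$ only in the origin.
  A regular $1$-probe sufficiently close to this hyperplane therefore pierces no simplex.
  Apply Lemma~\ref{lem:move} to this probe and a regular probe that attains the degree.
\end{proof}

\section{Counting $k$-Facets}
\label{sec:4}

Corollary~\ref{cor:lovasz} does not apply to links, whose vectors need not lie in a half-space.
This section shows that the degrees of the links are nevertheless small on average, and that this limits the size of the family.
Throughout, $\F$ is balanced and $j, m \leq d$.

\subsection{Lower Bound on Intersections}
\label{sec:4.1}

A family of large degree behaves like an arrangement of hyperplanes, in the sense that many $m$-tuples of its simplices have a common point.
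Let $X(\F)$ be the number of tuples $(\Delta_1, \ldots, \Delta_m) \in \F^m$ of pairwise disjoint simplices with $\cone \Delta_1 \cap \cdots \cap \cone \Delta_m \neq \emptyset$.

\begin{lemma}
  \label{lem:bezout}
  We have $X(\F) \geq 2^{1-m} \delta(\F)^m - O(n^{m^2-1})$.
\end{lemma}
\begin{proof}
  The diagonal, $D = \{(y, \ldots, y) \mid y \in U\} \subseteq U^m$, is an $m$-probe.
  By (G2), it is regular for every tuple of pairwise disjoint simplices, and it pierces such a tuple if and only if the cones have a common vector.
  Let $E$ be a regular probe sufficiently close to $D$.
  Only $O(n^{m^2-1})$ tuples contain two simplices that are not disjoint, so
  $$
    N(E,\F) \leq X(\F) + O(n^{m^2-1}) .
  $$
  Now let $L$ be a regular $1$-probe that attains the degree.
  By \eqref{eq:product}, we have $N(L_m,\F) \geq 2^{1-m}\delta(\F)^m$.
  We compare $E$ and $L_m$ using Lemma~\ref{lem:move}.
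  The list has $O(n^{m-1})$ probes, each of which pierces at most $|\F|^{m-1} \leq n^{m(m-1)}$ tuples.
  Hence, $N(E,\F)$ and $N(L_m,\F)$ differ by $O(n^{m^2-1})$.
\end{proof}

\subsection{Upper Bound on Intersections}
\label{sec:4.2}

In the other direction, the degree limits the number of pierced tuples whose simplices share a vertex.

\begin{lemma}
  \label{lem:stars}
  For $j \geq 1$, every $j$-probe, $E$, satisfies
  $$
    \sum\nolimits_{p \in V} N(E,\st(p)) = O\big( n^{(m-1)(j-1)} \, \delta(\F) \big) .
  $$
\end{lemma}
\begin{proof}
  Let $\Phi_j$ be the maximum of the left-hand side over all $j$-probes.
  Every simplex belongs to $m$ stars, so $\Phi_1 = m\,\delta(\F)$.
  For $j \geq 2$, let $E$ be a regular probe that attains $\Phi_j$, and let $L$ be any regular $1$-probe.
  A star has at most $n^{m-1}$ simplices, so \eqref{eq:product} implies
  $$
    \sum\nolimits_{p} N(L_j,\st(p)) \leq \sum\nolimits_{p} N(L,\st(p))^j \leq n^{(m-1)(j-1)} \Phi_1 .
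  $$
  Apply Lemma~\ref{lem:move} to $E$ and $L_j$.
  All stars are balanced, and the list, $\mathcal H$, is the same for all of them.
  We can therefore add the inequalities and change the order of summation:
  \begin{align*}
    \Phi_j &\leq \sum\nolimits_p N(L_j,\st(p)) + 2 \sum\nolimits_{H \in \mathcal H} \sum\nolimits_p N(H,\st(p)) \\
           &\leq n^{(m-1)(j-1)} \Phi_1 + 2j(j+1) \, n^{m-1} \Phi_{j-1} .
  \end{align*}
  The claim follows by induction on $j$.
\end{proof}

\subsection{Degrees of Links}
\label{sec:4.3}

We connect the two bounds by looking at a star from its center.
For a point set, the picture is as follows.
An intersection in the link of $p$ is a ray that starts at $p$ and runs inside several simplices of the star.
The ray leaves each of them through the ridge opposite to $p$.
The closest of these exits is a point on one ridge that lies inside all the other simplices.

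\begin{lemma}
  \label{lem:step}
  For $m \geq 3$, we have
  $$
    \sum\nolimits_{p \in V} \delta(\F/p)^{m-1} = O\big( n^{(m-1)(m-2)} \, \delta(\F) + n^{(m-1)^2} \big) .
  $$
\end{lemma}
\begin{proof}
  For each ridge, $R$, let $D_R = \{(y, \ldots, y) \mid y \in \lin R\} \subseteq U^{m-2}$.
  This space has dimension $m-1$, so it is an $(m-2)$-probe.

  \medskip
  Let $(R_1, \ldots, R_{m-1})$ be a tuple counted by $X(\F/p)$.
  Its members are pairwise disjoint ridges of $V$ that avoid $p$, and there are vectors $y_\ell \in \cone R_\ell$ that agree modulo $p$.
  Write $y_\ell = y + \lambda_\ell \, p$.
  The numbers $\lambda_\ell$ are pairwise different by (G3).
  Letting $\lambda_i$ be the largest, we get
  $$
    y_i = y_\ell + (\lambda_i - \lambda_\ell) \, p \in \cone (R_\ell \cup \{p\})
  $$
  for every $\ell \neq i$.
  Moreover, $\lin R_i$ meets the spans of the other $R_\ell \cup \{p\}$ in just the line through $y_i$.
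  Indeed, the projection along $p$ is injective on $\lin R_i$, and it maps this intersection into the line given by (G2) for $V/p$.
  It follows that $D_{R_i}$ pierces the tuple $(R_\ell \cup \{p\})_{\ell \neq i}$, whose simplices belong to $\st(p)$.

  \medskip
  Given $p$, we can recover the original tuple from $i$, $R_i$, and the pierced tuple.
  There are at most $n^{m-1}$ ridges, so Lemma~\ref{lem:stars} with $j=m-2$ gives
  $$
    \sum\nolimits_p X(\F/p) \leq (m-1) \sum\nolimits_R \sum\nolimits_p N(D_R,\st(p))
    = O\big( n^{m-1} \cdot n^{(m-1)(m-3)} \, \delta(\F) \big) .
  $$
  On the other hand, Lemma~\ref{lem:bezout} applies to each link, with $m-1$ in place of $m$, and gives
  $$
    \delta(\F/p)^{m-1} \leq 2^{m-2} X(\F/p) + O(n^{(m-1)^2-1}) .
  $$
  Adding over the at most $n$ vectors $p$ completes the proof.
\end{proof}

For a sequence of distinct vectors, $\sigma = (p_1, \ldots, p_s)$, write $\F/\sigma$ for the iterated link.
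Once $\sigma$ uses half the vertices of a simplex, the degrees of the links account for the entire family.

\begin{lemma}
  \label{lem:half}
  For $m \geq 3$, we have $|\F| \leq \sum_\sigma \delta(\F/\sigma)$, in which the sum is over all sequences of $\lfloor m/2 \rfloor$ distinct vectors of $V$.
\end{lemma}
\begin{proof}
  Fix a regular $1$-probe, $L$.
  For $\Delta \in \F$, the line $L \cap \lin \Delta$ is spanned by a vector, $w$, with $m$ non-zero coordinates.
  Replacing $w$ by $-w$ if necessary, at least $\lceil m/2 \rceil$ of them are positive.
  Select $\lceil m/2 \rceil$ vectors of $\Delta$ with positive coordinates, let $\sigma$ list the others, and assign $\Delta$ to $\sigma$.

  Since $L \cap \lin \sigma = \{0\}$, the image of $L$ in $U/\lin \sigma$ is a $1$-probe.
  It meets the span of $\Delta \setminus \sigma$ in the line through the image of $w$, and therefore pierces $\Delta \setminus \sigma$.
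  This probe depends only on $\sigma$, so at most $\delta(\F/\sigma)$ simplices are assigned to $\sigma$.
\end{proof}

\subsection{The Upper Bound}
\label{sec:4.4}

It remains to apply Lemma~\ref{lem:step} repeatedly, starting with Corollary~\ref{cor:lovasz} and ending with Lemma~\ref{lem:half}.

\begin{theorem}
  \label{thm:main}
  Let $d \geq 3$ and $c_d = (d-1)(d-2)\cdots\lceil d/2\rceil$.
  For every $k$, a set of $n$ points in general position in $\R^d$ has $O(n^{d-1/c_d})$ $k$-facets.
\end{theorem}
\begin{proof}
  Perturb the points as in Section~\ref{sec:2.3}, and let $\F$ be the family of $k$-facets.
  By Lemma~\ref{lem:balance}, it is balanced, and so are its iterated links.
  For a sequence, $\sigma$, of $s \leq \lfloor d/2 \rfloor$ distinct points, set
  $$
    x_\sigma = \frac{\delta(\F/\sigma)}{n^{d-s}}
    \qquad \text{and} \qquad
    \varepsilon_s = \frac{1}{n^s} \sum\nolimits_{|\sigma|=s} x_\sigma .
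  $$
  Corollary~\ref{cor:lovasz} says $\varepsilon_0 \leq 4/n$, and Lemma~\ref{lem:half} says $|\F| \leq n^d \varepsilon_{\lfloor d/2 \rfloor}$.

  \medskip
  Let $s < \lfloor d/2 \rfloor$, so that $m = d-s \geq 3$.
  Apply Lemma~\ref{lem:step} to $\F/\sigma$ and divide by $n^{(m-1)^2+1}$.
  Since $(m-1)(m-2)+m = (m-1)^2+1$, we get
  $$
    \frac{1}{n} \sum\nolimits_{p \notin \sigma} x_{\sigma p}^{\,m-1} = O\Big( x_\sigma + \frac{1}{n} \Big) .
  $$
  Add these inequalities over all $\sigma$ of length $s$ and divide by $n^s$.
  There are at most $n^{s+1}$ sequences of length $s+1$, so the power mean inequality gives
  \begin{equation}
    \varepsilon_{s+1}^{\,d-s-1} = O\Big( \varepsilon_s + \frac{1}{n} \Big) .
    \label{eq:recursion}
  \end{equation}
  By induction, $\varepsilon_s = O(n^{-1/((d-1)(d-2)\cdots(d-s))})$ for $1 \leq s \leq \lfloor d/2 \rfloor$.
  For $s = \lfloor d/2 \rfloor$, the product in the exponent is $c_d$.
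\end{proof}

\begin{example}
  \label{ex:four}
  In $\R^4$, a line crosses $O(n^3)$ halving tetrahedra.
  The first use of Lemma~\ref{lem:step} gives $\sum_p \delta(\F/p)^3 = O(n^9)$, and hence $\sum_p \delta(\F/p) = O(n^{11/3})$.
  The second gives $\sum_{p,q} \delta(\F/pq)^2 = O(n^{17/3})$.
  By Lemma~\ref{lem:half} and the Cauchy--Schwarz inequality, there are $O(n \cdot n^{17/6}) = O(n^{23/6})$ halving tetrahedra.
\end{example}

\subsection{$k$-Sets and Coherent Hypertriangulations}
\label{sec:4.5}

To get a bound that is sensitive to $k$, we use a reduction by Agarwal, Aronov, Chan, and Sharir \cite{AACS98}; see also \cite[Sect.~11.1]{Mat02}.
It states that if the number of halving hyperplanes in $\R^d$ is $O(n^{d-\gamma})$, for a constant $\gamma>0$, then the number of $k$-facets is $O(n^{\lfloor d/2 \rfloor} (k+1)^{\lceil d/2 \rceil - \gamma})$, for all $0 \leq k \leq (n-d)/2$.

\begin{corollary}
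  \label{cor:ksets}
  Let $d \geq 3$ and $1 \leq k \leq n/2$.
  A set of $n$ points in general position in $\R^d$ has
  $$
    O\big( n^{\lfloor d/2 \rfloor} \, k^{\lceil d/2 \rceil - 1/c_d} \big)
  $$
  $k$-sets.
  The same bound holds for the number of cells in a coherent level-$k$ hypertriangulation of $n$ points in $\R^{d-1}$.
\end{corollary}
\begin{proof}
  By Section~\ref{sec:2.1}, every facet of $\conv A^{(k)}$ comes from an $i$-facet with $k-d < i < k$, and each such $i$-facet gives at most two facets.
  Theorem~\ref{thm:main} and the reduction thus bound the number of facets.
  By \eqref{eq:cell}, each facet has at most $2^d$ vertices, so the bound extends to the faces of all dimensions.
\end{proof}

In particular, there are $O(n^2 k^{11/6})$ $k$-sets in $\R^4$ and $O(n^2 k^{35/12})$ $k$-sets in $\R^5$.

\section{Concluding Remarks}
\label{sec:5}

The true number of $k$-sets remains unknown.
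We mention two questions that arise from the proof.

\medskip \noindent \textbf{High dimensions.}
The constant $c_d$ grows faster than any polynomial because the exponents in \eqref{eq:recursion} multiply.
For this reason, Theorem~\ref{thm:main} falls behind \cite{Rub24} from $d=12$ on.
It would help to pass from $\F$ to the link of a larger face in one step.
The obstacle is in the proof of Lemma~\ref{lem:step}: segments that start at a common point and run along the same ray are nested, but triangles with a common edge in the same half-plane need not be.
Can balance be combined with point selection to get a better exponent in every dimension?

\medskip \noindent \textbf{Balanced families.}
Lemma~\ref{lem:balance} is the only property of $k$-facets we have used, so Theorem~\ref{thm:main} holds for every balanced family on a generic point set.
How large can such a family be?
In particular, we do not know whether the exponent $d-s-1$ in \eqref{eq:recursion} can be lowered.

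\end{document}
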